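\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=20mm,vmargin=30mm]{geometry}
\setlist[enumerate]{leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cav}{Caveat}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\GL{\mathrm{GL}}
\newcommand\U{\mathrm{U}}
\newcommand\tU{\widetilde{\mathrm{U}}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\g{\mathfrak{g}}
\renewcommand\k{\mathfrak{k}}
\newcommand\q{\mathfrak{q}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\LL{\mathcal{L}}
\newcommand\OO{\mathcal{O}}
\newcommand\UU{\mathcal{U}}
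\newcommand\XX{\mathcal{X}}
\newcommand\pp{\mathbf{p}}
\newcommand\qq{\mathbf{q}}

\title{Theta lifting and rigid branching laws for real unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We use theta lifting to carry Katz's middle convolution over to representations of real unitary groups.
As a result, every rigid type of local system on the punctured line gives a branching law.
For non-resonant parameters, exactly one tuple in the corresponding product of packets of cohomologically induced representations has an invariant multilinear form.
This form is unique up to scalars, and the tuple is given explicitly and by the orbit method.
The trilinear and Gan--Gross--Prasad theorems for discrete series are the hypergeometric case.
Conversely, among indivisible types, only the rigid ones have generic multiplicity one.
\end{abstract}

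\section{Introduction}

Theta lifting and branching laws for real unitary groups have developed together.
He \cite{he} and Xue \cite{xue} used theta lifts to prove the Gan--Gross--Prasad conjecture \cite{ggp1} for discrete series and for tempered representations of $\U(p,q)$.
In the other direction, He's theorem enters the work of Ichino \cite{ichino}.
Extending a theorem of Li \cite{li}, Ichino showed that the nonzero theta lifts of discrete series to larger unitary groups are modules $A_\q(\lambda)$ in the weakly fair range.

The Gan--Gross--Prasad law and the trilinear law of Prasad \cite{prasad} and Loke \cite{loke} have the same shape.
As the real form and the members of the packets vary, an invariant form occurs exactly once, and root numbers tell us where.
It is natural to ask which other branching problems behave in this way.
Examples have mostly been sought among spherical subgroups, where one hopes for a multiplicity one theorem like that of Sun--Zhu \cite{sz}.
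We answer the question for tensor products of any number of modules $A_\q(\lambda)$ with generic parameters.
The property that matters turns out to be rigidity in the sense of Katz \cite{katz}.

Consider a parameter $\psi=((c_1,m_1),\dots,(c_d,m_d))$ of rank $n=m_1+\dots+m_d$ as in \S\ref{ss:packets}.
Its packet consists of modules $A_\q(\nu)$ of the groups $\U(p,q)$ with $p+q=n$, indexed by the Levi subgroups $\prod_t\U(p_t,q_t)$ with $p_t+q_t=m_t$.
Every discrete series representation, and every irreducible unitary representation with nonzero cohomology, lies in such a packet.
To a member $\pi$ we attach the orbit $\OO_\pi$ of self-adjoint matrices having the eigenvalue $c_t$ on a subspace of signature $(p_t,q_t)$ for each $t$.

Given $k$ parameters of rank $n$, we call the $k$ sequences $(m_t)$ their \emph{type}.
The type is a dimension vector $\alpha$ of a star-shaped quiver, and it is called \emph{rigid} if $\alpha$ is a real root.
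These are the multiplicities of eigenvalues of rigid local systems with generic semisimple local monodromy \cite{katz,cb}.
Our main result (Theorem \ref{t:main} together with Proposition \ref{p:dict}) gives the following.

\begin{thm}
\label{t:intro}
Let $\psi_1,\dots,\psi_k$ be parameters of rank $n$ and of rigid type, such that the product of their central characters is trivial.
Assume that they are non-resonant in the sense of \S\ref{ss:statement}.
Let $(\pi_1,\dots,\pi_k)$ run over the tuples of members of their packets on a common group $\U(p,q)$, with $\U(p,q)$ and $\U(q,p)$ identified.
\begin{enumerate}
\item There is exactly one tuple such that $\pi_1\otimes\dots\otimes\pi_k$ has a nonzero invariant linear form.
The form is unique up to scalars and is continuous on the Casselman--Wallach globalizations.
\item The signatures of this tuple are given by an explicit product of transvections, and their parities by a product of root numbers.
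\item If $c_1>\dots>c_d$ in each $\psi_j$, then this tuple is the only one with $0\in\OO_{\pi_1}+\dots+\OO_{\pi_k}$.
\item For every tuple and every $i>0$, we have $H_i(\g,\k;\pi_1\otimes\dots\otimes\pi_k)=0$.
\end{enumerate}
\end{thm}

Non-resonance excludes only finitely many hyperplanes.
It holds for all parameters if the quiver is of Dynkin type, or if the type is in Simpson's list \cite{simpson}:
\begin{equation}
\label{eq:simpson}
\begin{array}{lll}
(n-1,1),(1^n),(1^n); &\qquad& (r,r),(r,r-1,1),(1^{2r});\\[1mm]
(r+1,r),(r,r,1),(1^{2r+1}); && (4,2),(2,2,2),(1^6).
\end{array}
\end{equation}
The first, hypergeometric, entry corresponds to the Gan--Gross--Prasad problem, and for $n=2$ to the trilinear one.
A general rigid type may have any number of factors, all of them non-tempered.
The same method treats restriction to $\U(p_1,q_1)\times\dots\times\U(p_r,q_r)$.

There is also a converse (Theorem \ref{t:converse}).
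Suppose that $\alpha$ is indivisible and that the parameters are generic.
If $\alpha$ is not a root, there is no invariant form on any real form.
If $\alpha$ is an imaginary root, the multiplicities are unbounded.

The proof is local and does not use the endoscopic classification.
We write each $\pi_j$ as an iterated theta lift of a character.
The problem then concerns the Weil representation of a product of unitary groups, one for each vertex of the quiver.
The main point is that the answer is invariant under the Weyl group of the quiver (Theorem \ref{t:reflection}).
Dimension vectors transform by reflections, and signatures by transvections.
This invariance rests on a duality (Proposition \ref{p:duality}).
If $W=V\oplus V'$, then, outside an explicit resonant range, the full theta lift to $\U(W)$ of a character of $\U(V)$ is also a full theta lift of a character of $\U(V')$, up to a twist.

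Several ingredients have antecedents.
Reduction by reflections is Katz's algorithm, in the form given to it by Crawley-Boevey \cite{cb} using the reflection functors of \cite{cbh}.
For compact groups, our invariance reduces to the castling of semi-invariants of quivers \cite{kac}.
Bezrukavnikov--Losev \cite{bl} quantized the reflections at the level of algebras, and we pass through a Grassmannian as they do.
Theta lifts of characters of $\U(p,q)$ were determined by Paul--Trapa \cite{pt}.
Signatures of rigid local systems were studied by Beukers--Heckman \cite{bh} and Dettweiler--Sabbah \cite{ds}.

The closest results we know are those of Hausel--Letellier--Rodriguez-Villegas \cite{hlrv} and Letellier \cite{letellier}.
They relate tensor products of generic characters of $\GL_n(\mathbb{F}_q)$ to the same root systems by counting points.
Over $\R$, the existing results that we know of on hypergeometric type are \cite{prasad,loke,he,xue} and, for non-tempered parameters, \cite{ccw}.
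We know of no earlier result for general rigid types.

\begin{cav}
Non-resonance cannot be omitted in general (Remark \ref{r:resonance}), and we do not compute resonant multiplicities.
For imaginary roots we obtain only Weyl group invariance and unboundedness.
We also do not treat packets with a continuous parameter, so the full tempered Gan--Gross--Prasad theorem is not contained in our result.
\end{cav}

We fix the Weil representation in \S\ref{s:theta} and the packets in \S\ref{s:rep}.
The results are stated in \S\ref{s:main}.
They are deduced in \S\ref{s:proof} from a computation of iterated theta lifts, which is carried out in \S\ref{s:chain}.

\subsection*{Notation}

Representations are $(\g,\k)$-modules unless they are called smooth, and $H_*(\g,\k;-)$ is relative Lie algebra homology.
We write $\pi^\infty$ for the Casselman--Wallach globalization of $\pi$.
For a smooth Fr\'echet representation $F$, we put $F_\g=F/\overline{\g F}$.
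For a smooth closed subvariety $Y$ of a smooth variety, $\delta_Y$ is the $D$-module direct image of the structure sheaf of $Y$.

\section{Local theta lifting}
\label{s:theta}

This section sets up a normalization of the Weil representation which needs no splitting characters.

\subsection{Hermitian spaces}

A Hermitian space $V$ of signature $(p,q)$ will come with an orthogonal decomposition $V=V_+\oplus V_-$ into a positive and a negative definite part.
Put
\[
\sigma(V)=p-q,\qquad \g_V=\gl(V),\qquad \k_V=\gl(V_+)\oplus\gl(V_-).
\]
Let $V^-$ be $V$ with the form negated, and give $V^*$ the dual form.
We identify the unitary groups of $V$, $V^-$ and $V^*$.
Let $\tU(V)$ be the double cover of $\U(V)$ on which $\det^{1/2}$ is defined, or the trivial group if $V=0$.
It is connected, so invariance can be tested on the Lie algebra.

\subsection{Weil representations}
\label{ss:weil}

Let $V$ and $W$ be Hermitian spaces of dimensions $m$ and $N$.
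The space $X=\Hom(V,W)$ has the Hermitian form $\Tr(x^\dagger y)$, where $\dagger$ denotes the adjoint.
Its imaginary part makes $\U(V)\times\U(W)$ a dual pair.
The positive part of $X$ is
\[
L=\Hom(V_+,W_+)\oplus\Hom(V_-,W_-).
\]
For a suitable additive character, the Fock model of the Weil representation of $\tU(V)\times\tU(W)$ is
\[
\omega(V,W)=\Gamma(X,\delta_L).
\]
Here $\g_V\oplus\g_W$ acts by the differential operators obtained by differentiating
\begin{equation}
\label{eq:action}
((g,h)f)(x)=\det(g)^{N/2}\det(h)^{-m/2}f(h^{-1}xg).
\end{equation}
Let $\omega^\infty(V,W)$ be the smooth Weil representation, which contains $\omega(V,W)$ as a dense subspace.
We have
\begin{equation}
\label{eq:weil}
\begin{gathered}
\omega(V,W\oplus W')\cong\omega(V,W)\otimes\omega(V,W'),\qquad \omega(V,W)\cong\omega(W^*,V^*),\\
\omega(W,V)\cong\omega(V,W^-)\cong\omega(V^-,W).
\end{gathered}
\end{equation}
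Each of these comes from an equivariant isomorphism of real symplectic spaces, the last line from $x\mapsto x^\dagger$.
Hence they also hold for $\omega^\infty$, with the completed tensor product.

We will use the theorem of Bao--Sun \cite{baosun}.
It says that if $\pi\boxtimes\pi'$ is an irreducible quotient of $\omega(V,W)$, then $\pi^\infty\mathbin{\hat\otimes}\pi'^\infty$ is a quotient of $\omega^\infty(V,W)$.

\section{Representations of real unitary groups}
\label{s:rep}

Here we introduce the packets and recall their realization on flag varieties.

\subsection{Parameters and packets}
\label{ss:packets}

A \emph{parameter} of rank $n$ is a sequence $\psi=((c_1,m_1),\dots,(c_d,m_d))$, where the $m_t$ are positive integers with sum $n$ and
\begin{equation}
\label{eq:param}
c_t\in\Z+\tfrac12(n-m_t),\qquad c_t-c_{t+1}\ge\tfrac12|m_t-m_{t+1}|.
\end{equation}
Think of $(c_t,m_t)$ as the segment
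\[
\{c_t+\tfrac{m_t-1}{2},\ c_t+\tfrac{m_t-3}{2},\ \dots,\ c_t-\tfrac{m_t-1}{2}\}.
\]
The inequality says that both ends of the segments decrease weakly.

Let $\pp=(p_t)$ and $\qq=(q_t)$ be sequences of nonnegative integers with $p_t+q_t=m_t$, and put $p=\sum p_t$ and $q=\sum q_t$.
Let $\q=\q_{\pp,\qq}$ be the $\theta$-stable parabolic subalgebra of \cite[\S 3.2]{ichino}, whose Levi subgroup in $\U(p,q)$ is $\prod_t\U(p_t,q_t)$.
We put
\[
\pi(\psi;\pp,\qq)=A_\q(\nu),\qquad \nu={\det}^{\nu_1}\boxtimes\dots\boxtimes{\det}^{\nu_d},\qquad
\nu_t=c_t+\frac12\Big(\sum_{u<t}m_u-\sum_{u>t}m_u\Big).
\]
Its infinitesimal character is the union of the segments, and its central character is $z\mapsto z^{\sum m_tc_t}$.
As $\nu$ is weakly fair, cohomological induction vanishes outside the middle degree and $A_\q(\nu)$ is unitary \cite{kv}.
Moreover $A_\q(\nu)$ is irreducible or zero \cite{matumoto,trapa}.

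We call this family, indexed by $(\pp,\qq)$, the \emph{packet} of $\psi$.
It is an $A$-packet by \cite{mr}, but we do not need this fact.
If all $m_t=1$ and the $c_t$ are distinct, it is the packet of discrete series with infinitesimal character $(c_1,\dots,c_n)$.
Interchanging $\pp$ and $\qq$ amounts to identifying $\U(p,q)$ with $\U(q,p)$.

It is convenient to allow $m_t=0$, in which case the block is omitted.
We also allow a common shift of the $c_t$ by $\frac12$, which amounts to a twist by $\det^{1/2}$.

\subsection{Flag varieties}

Let $W$ have signature $(p,q)$.
Let $\Fl$ be the variety of flags $W=\UU_0\supset\UU_1\supset\dots\supset\UU_d=0$ with $\dim\UU_{t-1}/\UU_t=m_t$.
Let $Y\subset\Fl$ consist of the flags which are compatible with $W=W_+\oplus W_-$ and whose $t$-th quotient has signature $(p_t,q_t)$.
It is a product of two flag varieties.
Put
\[
\LL_\nu=\bigotimes_t\det(\UU_{t-1}/\UU_t)^{\nu_t}.
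\]
The duality theorem for partial flag varieties (see \cite{oshima}) identifies $H^j(\Fl,\delta_Y\otimes\LL_\nu)$ with the module cohomologically induced from $\nu$ in $j$ degrees below the middle one.
Thus
\begin{equation}
\label{eq:loc}
\Gamma(\Fl,\delta_Y\otimes\LL_\nu)\cong\pi(\psi;\pp,\qq),\qquad H^j(\Fl,\delta_Y\otimes\LL_\nu)=0\quad(j>0).
\end{equation}

\section{Statement of the main theorem}
\label{s:main}

We state the results for an arbitrary quiver and then translate them into branching laws.

\subsection{Setup}

Let $Q$ be a finite quiver without loops, with vertex set $I$.
Let $(e_i)$ be the standard basis of $\Z^I$.
Define a symmetric and an alternating form on $\Z^I$ by
\[
(\alpha,\beta)=2\sum_i\alpha_i\beta_i-\sum_{i\to j}(\alpha_i\beta_j+\alpha_j\beta_i),\qquad
\{\alpha,\beta\}=\sum_{i\to j}(\alpha_i\beta_j-\alpha_j\beta_i),
\]
where $i\to j$ runs over the arrows.
They are congruent modulo $2$.
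Put
\[
r_i\alpha=\alpha-(e_i,\alpha)e_i,\qquad T_i\sigma=\sigma-\{e_i,\sigma\}e_i.
\]
For $\lambda\in\R^I$, define $r_i^*\lambda$ by $r_i^*\lambda\cdot\beta=\lambda\cdot r_i\beta$, where $\cdot$ is the dot product.

The real roots are the Weyl group translates of the $e_i$.
The positive imaginary roots are the translates of the nonzero $\alpha\ge0$ which have connected support and satisfy $(\alpha,e_i)\le0$ for all $i$ (see \cite{kac}).

We consider triples $(\alpha,\sigma,\lambda)$ with $\alpha,\sigma\in\Z^I$, $\sigma\equiv\alpha\bmod2$, and
\begin{equation}
\label{eq:integral}
\lambda\cdot\beta\in\Z+\tfrac12(\alpha,\beta)\qquad\text{for all }\beta\in\Z^I.
\end{equation}
Suppose that $|\sigma_i|\le\alpha_i$ for all $i$.
Choose Hermitian spaces $V_i$ with $\dim V_i=\alpha_i$ and $\sigma(V_i)=\sigma_i$, and put
\[
\Omega=\bigotimes_{i\to j}\omega(V_i,V_j)\otimes\bigotimes_i{\det}_{V_i}^{-\lambda_i}.
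\]
We attach three objects to the triple.
\begin{itemize}
\item The homology $H_*(\alpha,\sigma,\lambda)=H_*(\bigoplus_i\g_{V_i},\bigoplus_i\k_{V_i};\Omega)$. The dual of $H_0$ is the space of invariant linear forms on $\Omega$.
\item The space $B(\alpha,\sigma,\lambda)$ of continuous invariant linear forms on the smooth version $\Omega^\infty$.
\item The set $\XX(\alpha,\sigma,\lambda)$ of $\prod_i\U(V_i)$-orbits of families of maps $x_a:V_i\to V_j$, one for each arrow $a:i\to j$, such that
\begin{equation}
\label{eq:moment}
\sum_{a:\,i\to\bullet}x_a^\dagger x_a-\sum_{a:\,\bullet\to i}x_ax_a^\dagger=\lambda_i\cdot1_{V_i}\qquad\text{for all }i.
\end{equation}
\end{itemize}
If $|\sigma_i|>\alpha_i$ for some $i$, we declare the two spaces to be zero and the set to be empty.

\subsection{Reflections and rigid branching laws}
\label{ss:statement}

\begin{thm}
\label{t:reflection}
Let $i\in I$ and $\varepsilon=\pm1$, and assume that $\varepsilon\lambda_i\ge\frac12|(\alpha,e_i)|$.
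Then the triples
\[
(\alpha,\sigma,\lambda)\qquad\text{and}\qquad(r_i\alpha,\ T_i^\varepsilon\sigma,\ r_i^*\lambda)
\]
have isomorphic spaces $H_*$ and isomorphic spaces $B$.
If $\lambda_i\ne0$, their sets $\XX$ are in bijection.
\end{thm}

Let $\alpha$ be a positive real root.
A \emph{reduction} of $\alpha$ is a sequence of vertices $i_1,\dots,i_l$ such that $r_{i_l}\cdots r_{i_1}\alpha=e_j$ for some $j$.
Put $\beta_t=r_{i_1}\cdots r_{i_{t-1}}e_{i_t}$.
We call $\lambda$ \emph{non-resonant} if, for some reduction,
\begin{equation}
\label{eq:nonres}
\lambda\cdot\beta_t\ne0\quad\text{and}\quad|\lambda\cdot\beta_t|\ge\tfrac12|(\alpha,\beta_t)|\qquad(1\le t\le l).
\end{equation}

There is always a reduction which lowers the height at each step, and for such a reduction no $\beta_t$ is proportional to $\alpha$.
Hence the resonant $\lambda$ with $\lambda\cdot\alpha=0$ lie on finitely many affine hyperplanes of $\alpha^\perp$.
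By \eqref{eq:integral}, the condition at step $t$ is automatic if $(\alpha,\beta_t)=1$.

For $\kappa\in\frac12\Z$, let $\epsilon(\kappa)$ be $1$ if $\kappa\in\Z$ and $\sgn\kappa$ otherwise.
This is the root number of the character $(z/|z|)^{2\kappa}$ of $\C^\times$, for the additive character used in \cite{ichino}.

\begin{thm}
\label{t:main}
Let $\alpha$ be a positive real root.
Let $\lambda$ satisfy \eqref{eq:integral} and $\lambda\cdot\alpha=0$, and assume that \eqref{eq:nonres} holds for the reduction $i_1,\dots,i_l$.
Put $\varepsilon_t=\sgn(\lambda\cdot\beta_t)$ and
\[
\sigma(\lambda)=T_{i_1}^{-\varepsilon_1}\cdots T_{i_l}^{-\varepsilon_l}e_j.
\]
\begin{enumerate}
\item If $\sigma=\pm\sigma(\lambda)$, then $H_0(\alpha,\sigma,\lambda)$ and $B(\alpha,\sigma,\lambda)$ are $1$-dimensional, and $\XX(\alpha,\sigma,\lambda)$ is a point.
For all other $\sigma$, the two spaces are zero and the set is empty.
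\item We have $H_h(\alpha,\sigma,\lambda)=0$ for all $\sigma$ and all $h>0$.
\item Put $q_i=\frac12(\alpha_i-\sigma(\lambda)_i)$. Then
\[
(-1)^{q_i}=\eta_i\prod_{t=1}^l\epsilon(\lambda\cdot\beta_t)^{(\beta_t)_i},
\]
where the sign $\eta_i$ depends on $\alpha$ and the reduction but not on $\lambda$.
\end{enumerate}
\end{thm}

\begin{thm}
\label{t:converse}
Assume that $Q$ has no oriented cycles and that $\alpha\ge0$ is indivisible.
Let $\lambda$ run over the elements of $\alpha^\perp$ satisfying \eqref{eq:integral}.
\begin{enumerate}
\item If $\alpha$ is not a root, then for $\lambda$ outside finitely many affine hyperplanes of $\alpha^\perp$, we have $H_*(\alpha,\sigma,\lambda)=0$ for all $\sigma$.
\item If $\alpha$ is an imaginary root, then $\max_\sigma\dim H_0(\alpha,\sigma,\lambda)$ is unbounded on the complement of any finite union of affine hyperplanes of $\alpha^\perp$.
\end{enumerate}
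\end{thm}

\subsection{Tensor products and restrictions}
\label{ss:dict}

To a parameter $\psi$ we attach a \emph{leg}
\[
d-1\longrightarrow\cdots\longrightarrow1\longrightarrow0.
\]
Given a member $\pi(\psi;\pp,\qq)$ of its packet, we put
\begin{equation}
\label{eq:leg}
\alpha_t=\sum_{u>t}m_u,\quad\sigma_t=\sum_{u>t}(p_u-q_u)\quad(0\le t<d),\qquad\lambda_t=c_t-c_{t+1}\quad(1\le t<d).
\end{equation}
For parameters $\psi_1,\dots,\psi_k$ of rank $n$, we glue the $k$ legs at the vertex $0$ and put
\[
\lambda_0=-\sum_jc_1(\psi_j).
\]
Then \eqref{eq:integral} holds.
The condition $\lambda\cdot\alpha=0$ says that the product of the central characters is trivial.
We call the parameters non-resonant if $\lambda$ is.

\begin{prop}
\label{p:dict}
Let $\pi_j$ be a member of the packet of $\psi_j$ on $\U(p,q)$ for each $j$, and let $(\alpha,\sigma,\lambda)$ be as above.
\begin{enumerate}
\item We have $H_*(\alpha,\sigma,\lambda)\cong H_*(\g,\k;\pi_1\otimes\dots\otimes\pi_k)$.
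Moreover, $B(\alpha,\sigma,\lambda)$ is the space of continuous invariant multilinear forms on $\pi_1^\infty\times\dots\times\pi_k^\infty$.
If a vector $\sigma'$ does not come from a tuple of members, then $H_*(\alpha,\sigma',\lambda)=0$.
\item If $c_1>\dots>c_d$ in each $\psi_j$, then $\XX(\alpha,\sigma,\lambda)$ is the set of $\U(p,q)$-orbits of solutions of
\[
A_1+\dots+A_k=0,\qquad A_j\in\OO_{\pi_j}.
\]
\end{enumerate}
\end{prop}

Replacing $\sigma$ by $-\sigma$ interchanges $\pp$ and $\qq$ in every factor, and restriction from $\pi^\infty$ to $\pi$ is injective on continuous forms.
So Theorem \ref{t:intro} follows from Theorem \ref{t:main} and Proposition \ref{p:dict}.

\begin{rem}
\label{r:restriction}
Let $W=W_1\oplus\dots\oplus W_r$.
Let $\pi$ be a member of a packet on $\U(W)$ with $d\ge2$, and let $\tau_j$ be a member of a packet on $\U(W_j)$.
Form a tree from the leg of $\pi$ by replacing the vertex $0$ with $r$ vertices carrying $W_1,\dots,W_r$, each of which receives an arrow from the vertex $1$.
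At $W_j$, attach the leg of $\tau_j$ and set $\lambda=-c_1(\pi)-c_1(\tau_j)$.
By \eqref{eq:weil} and the proof of Proposition \ref{p:dict}, this tree computes the $\prod_j\U(W_j)$-invariant forms on $\pi\otimes\tau_1\otimes\dots\otimes\tau_r$.
So our theorems also give branching laws to these subgroups.
The Bessel case of the Gan--Gross--Prasad problem is $r=2$ and $\dim W_2=1$.
\end{rem}

\subsection{Examples}
\label{ss:examples}

On a star-shaped quiver, the reflection at the vertex $t\ge1$ of a leg interchanges $m_t$ and $m_{t+1}$, and $(\alpha,e_t)=m_{t+1}-m_t$.
The reflection $r_0$ subtracts
\[
(\alpha,e_0)=\sum_jm_1(\psi_j)-(k-2)n
\]
from $n$ and from each $m_1(\psi_j)$.

By \eqref{eq:param}, we have $|c_t-c_u|\ge\frac12|m_t-m_u|$ for all $t$ and $u$.
So we can sort each sequence $(m_t)$ into decreasing order by steps which satisfy \eqref{eq:nonres}.

For a sorted type in \eqref{eq:simpson}, we have $(\alpha,e_0)=1$.
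After applying $r_0$, the sequences can be sorted again by steps with $(\alpha,e_t)=1$.
The effect on the four types is as follows:
\begin{itemize}
\item the first type of rank $n$ becomes the first type of rank $n-1$;
\item the second and third types turn into each other, with the rank lowered by one, until we reach $(2,1),(1^3),(1^3)$, which is of the first type;
\item the last type becomes the third type with $r=2$.
\end{itemize}
We thus obtain a reduction in which every step after the initial sorting has $(\alpha,\beta_t)=1$.
Hence all parameters of these types are non-resonant.
The same is true for a Dynkin quiver, since there $|(\alpha,\beta)|\le1$ for roots $\beta\ne\pm\alpha$.

For an example with many factors, let $n\ge2$ and take $n+1$ parameters $\psi_j=((a_j,n-1),(b_j,1))$ with $a_j>b_j$ and $\sum_j((n-1)a_j+b_j)=0$.
Put $a=\sum_ja_j$, so that $\lambda_0=-a$ and $na=\sum_j(a_j-b_j)$.
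By \eqref{eq:param} and \eqref{eq:integral}, we have $a\ge\frac{n-1}2$.
So $r_0$, followed by the reflections at the $n+1$ outer vertices, is a reduction satisfying \eqref{eq:nonres}.
Theorem \ref{t:main} gives the following answer.
The distinguished tuple lives on $\U(n-q,q)$, where
\[
q=\#\{j\mid a_j-b_j>a\}.
\]
The block of length one in $\pi_j$ has signature $(0,1)$ if $a_j-b_j>a$, and $(1,0)$ otherwise.
For $n=2$, this is the trilinear law: the group is compact exactly when the numbers $a_j-b_j$ satisfy the triangle inequalities.

\begin{rem}
\label{r:resonance}
The representation $S=\operatorname{Sym}^b\C^3$ of $\U(3)$ has the parameter $((b+1,1),(-\frac12,2))$.
The tuple $(S,S,S^\vee,S^\vee)$ is of rigid type, but its space of invariant forms has dimension $b+1$.
So non-resonance is needed in Theorem \ref{t:intro}.
\end{rem}

\begin{rem}
Theorem \ref{t:converse} also applies to tensor products.
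In part (2), we may take $\lambda$ far from the walls of the reflections in the legs.
Theorem \ref{t:reflection} then lets us move $\lambda$ into the range \eqref{eq:param}.
So the multiplicities are unbounded for some ordering of the sequences $(m_t)$.
\end{rem}

\section{Proof of the main theorem}
\label{s:proof}

All the results above will be deduced from Proposition \ref{p:chain}, whose proof is postponed to \S\ref{s:chain}.

\subsection{Iterated theta lifts of characters}

Let $V_0=W,V_1,\dots,V_{d-1}$ be Hermitian spaces, and put $V_d=0$.
Put $\alpha_t=\dim V_t$ and $m_t=\alpha_{t-1}-\alpha_t$.
For $1\le t<d$, let
\[
\lambda_t\in\Z+\tfrac12(m_t+m_{t+1}),\qquad\lambda_t\ge\tfrac12|m_t-m_{t+1}|.
\]
Put
\[
\g=\bigoplus_{t=1}^{d-1}\g_{V_t},\qquad\k=\bigoplus_{t=1}^{d-1}\k_{V_t},\qquad
\Omega=\bigotimes_{t=1}^{d-1}\omega(V_t,V_{t-1})\otimes{\det}_{V_t}^{-\lambda_t}.
\]
We define a representation $\pi$ of $\tU(W)$ as follows.
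Suppose first that each $V_t$ embeds isometrically in $V_{t-1}$, and let $(p_t,q_t)$ be the signature of the orthogonal complement.
Then we put $\pi=\pi(\psi;\pp,\qq)$, where $\psi$ has the lengths $m_t$ and the centers $c_t=-(\lambda_1+\dots+\lambda_{t-1})$.
Otherwise we put $\pi=0$.

\begin{prop}
\label{p:chain}
We have
\[
H_0(\g,\k;\Omega)\cong\pi,\qquad H_h(\g,\k;\Omega)=0\quad(h>0),\qquad(\Omega^\infty)_\g\cong\pi^\infty.
\]
\end{prop}

We will say that $\Omega$ \emph{reduces to} $\pi$ when these three statements hold.

Suppose that $\Omega$ reduces to $\pi$.
Let $G'$ be a product of groups $\tU(V')$ which maps to $\tU(W)$, and let $F$ be a $(\g',\k')$-module.
Taking homology with respect to $\g$ first, we get
\begin{equation}
\label{eq:stages}
H_*(\g\oplus\g',\k\oplus\k';\Omega\otimes F)\cong H_*(\g',\k';\pi\otimes F).
\end{equation}
Similarly, let $F^\infty$ be a smooth Fr\'echet representation of $G'$.
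Then the continuous invariant bilinear forms on $\Omega^\infty\times F^\infty$ are those on $\pi^\infty\times F^\infty$.
Indeed, such a form factors through $(\Omega^\infty)_\g$ in the first variable, and a separately continuous bilinear form on Fr\'echet spaces is continuous.

\subsection{Duality}

\begin{prop}
\label{p:duality}
Let $\dim W=N=m+m'$ with $m,m'\in\Z$.
Let $\lambda\in\Z+\frac N2$ satisfy $\lambda\ge\frac12|m-m'|$.
\begin{enumerate}
\item If $\dim V=m$, then $\omega(V,W)\otimes\det_V^{-\lambda}$ reduces to a representation $\Theta(V)$ of $\tU(W)$.
It is zero unless $V$ embeds in $W$.
\item If $\dim V'=m'$, then $\omega(V'^-,W)\otimes\det_{V'}^{\lambda}$ reduces to a representation $\Theta'(V')$ of $\tU(W)$.
It is zero unless $V'$ embeds in $W$.
\item If $W\cong V\oplus V'$, then $\Theta'(V')\cong\Theta(V)\otimes\det_W^\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is Proposition \ref{p:chain} with $d=2$.
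By \eqref{eq:weil}, we have $\omega(V'^-,W)\cong\omega(V'^*,W^*)$, and $\det_{V'}^\lambda=\det_{V'^*}^{-\lambda}$.
So (2) is (1) for the pair $(V'^*,W^*)$.

For (3), put $b=\lambda-\frac N2$, and let $\UU$ and $\UU'$ be the tautological bundles on $\Gr(m,W)$ and $\Gr(m',W^*)$.
By \eqref{eq:loc}, we have
\begin{align*}
\Theta(V)&=\Gamma\big(\Gr(m,W),\delta_Y\otimes(\det\UU)^{-b}\big)\otimes{\det}_W^{-m/2},\\
\Theta'(V')&=\Gamma\big(\Gr(m',W^*),\delta_{Y'}\otimes(\det\UU')^{-b}\big)\otimes{\det}_W^{m'/2}.
\end{align*}
Here $Y$ and $Y'$ consist of the graded subspaces having the signatures of $V$ and $V'$, respectively.
Taking annihilators identifies the two Grassmannians, and it identifies $Y$ with $Y'$.
Under this identification $\UU'=(W/\UU)^*$, so that $\det\UU'=\det\UU\otimes\det_W^{-1}$.
Hence the two modules differ by $\det_W$ raised to the power $b+\frac{m+m'}2=\lambda$.
\end{proof}

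\subsection{Proof of Theorem \ref{t:reflection}}

The second triple again satisfies \eqref{eq:integral}, and $(r_i^*\lambda)_i=-\lambda_i$.
By interchanging the two triples, we may therefore assume that $\varepsilon=1$.
The triples have the same dimensions and signatures at all vertices $j\ne i$.
We may assume that the spaces $V_j$ exist for these $j$, since otherwise there is nothing to prove.

Put
\[
W=\bigoplus_{i\to j}V_j\oplus\bigoplus_{j\to i}V_j^-,
\]
so that $\dim W=2\alpha_i-(\alpha,e_i)$ and $\sigma(W)=\{e_i,\sigma\}$.
By \eqref{eq:weil}, the tensor product of the Weil representations over the arrows at $i$ is $\omega(V_i,W)$.

If $W\cong V_i\oplus V'$, then $V'^-$ has dimension $(r_i\alpha)_i$, and
\[
\sigma(V'^-)=\sigma_i-\sigma(W)=(T_i\sigma)_i.
\]
So $V'^-$ is the space at $i$ for the second triple.
The restriction of $\det_W^{\lambda_i}$ to $\tU(V_j)$ is $\det_{V_j}^{-(e_i,e_j)\lambda_i}$, while
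\[
(r_i^*\lambda)_j=\lambda_j-(e_i,e_j)\lambda_i.
\]
The assertions on $H_*$ and $B$ now follow from Proposition \ref{p:duality}(3), together with \eqref{eq:stages} and its smooth analogue.
If only one of the two spaces at $i$ exists, then $V_i$ or $V'$, whichever exists, does not embed in $W$.
In that case both sides vanish, by Proposition \ref{p:duality}(1),(2).

Now let $\lambda_i>0$.
Assemble the maps $x_a$ for the arrows leaving $i$, and the maps $x_a^\dagger$ for the arrows entering $i$, into one map $x:V_i\to W$.
The equation \eqref{eq:moment} at $i$ reads $x^\dagger x=\lambda_i$.
An arrow joining $i$ and $j$ contributes the corresponding diagonal block of $-xx^\dagger$ to the equation at $j$.

Modulo $\U(V_i)$, giving $x$ amounts to giving a subspace of $W$ isometric to $V_i$.
If $P$ is the orthogonal projection onto this subspace, then $xx^\dagger=\lambda_iP$.
Let $V'$ be its orthogonal complement, and let $x':V'^-\to W$ be $\sqrt{\lambda_i}$ times the inclusion.
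Then
\[
x'^\dagger x'=-\lambda_i,\qquad x'x'^\dagger=-\lambda_i(1-P)=xx^\dagger-\lambda_i.
\]
Thus $x\mapsto x'$ turns solutions for $\lambda$ into solutions for $r_i^*\lambda$.
It is a bijection on orbits, since it consists in passing to the orthogonal complement.
\qed

\subsection{Proof of Theorem \ref{t:main}}

Put $\alpha^{(t)}=r_{i_t}\cdots r_{i_1}\alpha$ and $\lambda^{(t)}=r_{i_t}^*\cdots r_{i_1}^*\lambda$.
Then
\[
\lambda^{(t-1)}_{i_t}=\lambda\cdot\beta_t,\qquad(\alpha^{(t-1)},e_{i_t})=(\alpha,\beta_t).
\]
By \eqref{eq:nonres}, we can apply Theorem \ref{t:reflection} $l$ times.
This replaces $(\alpha,\sigma,\lambda)$ by
\[
(e_j,\ T_{i_l}^{\varepsilon_l}\cdots T_{i_1}^{\varepsilon_1}\sigma,\ \lambda^{(l)}),
\]
and we have $\lambda^{(l)}_j=\lambda\cdot\alpha=0$.
For this triple, the Hermitian spaces exist exactly when its second entry is $\pm e_j$.
In that case the group is $\tU(1)$, the representation $\Omega$ is trivial, and all the maps $x_a$ are zero.
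This proves (1) and (2).

For (3), regard the formula for $\sigma(\lambda)$ as a function of arbitrary signs $\varepsilon_t$.
Note that $T_i^{\pm1}\equiv r_i\bmod2$.
In particular, the vector
\[
\sigma'=T_{i_{t+1}}^{-\varepsilon_{t+1}}\cdots T_{i_l}^{-\varepsilon_l}e_j
\]
is congruent to $\alpha^{(t)}$ modulo $2$.
Changing $\varepsilon_t$ changes $T_{i_t}^{-\varepsilon_t}\sigma'$ by $\pm2\{e_{i_t},\sigma'\}e_{i_t}$, and $\{e_{i_t},\sigma'\}\equiv(\alpha,\beta_t)\bmod2$.
So it changes $\sigma(\lambda)$ by $2(\alpha,\beta_t)\beta_t$ modulo $4$.
It follows that
\[
(-1)^{q_i}\prod_t\varepsilon_t^{(\alpha,\beta_t)(\beta_t)_i}
\]
is independent of the signs.
Finally, \eqref{eq:integral} gives $\varepsilon_t^{(\alpha,\beta_t)}=\epsilon(\lambda\cdot\beta_t)$.
\qed

\subsection{Proof of Theorem \ref{t:converse}}

As long as $\alpha\ge0$, $\alpha$ is not one of the $e_j$, and $(\alpha,e_i)>0$ for some $i$, we replace $\alpha$ by $r_i\alpha$.
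The height drops, so the process stops.
Since $\alpha$ is indivisible, at each step it is not proportional to $e_i$.
Hence Theorem \ref{t:reflection} applies at every step for $\lambda$ outside finitely many affine hyperplanes.
It is therefore enough to treat the final vector $\alpha$.

Suppose that $\alpha$ is not a root.
Then the final vector has a negative coordinate or has disconnected support.
In the first case, $H_*=0$ by definition.
In the second case, let $\alpha'$ be the restriction of $\alpha$ to one component of its support.
The sum of the identity elements of the $\g_{V_i}$ over this component is central and lies in $\bigoplus_i\k_{V_i}$.
By \eqref{eq:action}, it acts on $\Omega$ by the scalar $-\lambda\cdot\alpha'$.
So $H_*=0$ off the hyperplane $\lambda\cdot\alpha'=0$, which proves (1).

Suppose that $\alpha$ is an imaginary root.
Then the final vector has connected support and satisfies $(\alpha,e_i)\le0$ for all $i$.
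Being indivisible, it is a Schur root \cite{kac}, that is, a general representation of $Q$ of dimension $\alpha$ has only scalar endomorphisms.
By \cite{schofield,king}, a general representation is then stable for some weight in $\alpha^\perp$.
Stability is given by finitely many strict inequalities, so it holds for all weights $\theta$ in an open cone of $\alpha^\perp$.

Take $\sigma=\alpha$, so that all $V_i$ are positive definite.
By \eqref{eq:action}, $H_0(\alpha,\alpha,\lambda)$ is the space of polynomial semi-invariants of weight $\lambda-\rho$ on $\bigoplus_{i\to j}\Hom(V_i,V_j)$, where $\rho_i=\frac12\{e_i,\alpha\}$.
For integral $\theta$ in the cone, the semi-invariants of the weights $u\theta$ with $u\ge0$ form a graded ring.
Its $\operatorname{Proj}$ has dimension $1-\frac12(\alpha,\alpha)\ge1$ by \cite{king}.
Hence $\dim H_0(\alpha,\alpha,u\theta+\rho)$ is unbounded in $u$.
If $\theta$ is parallel to none of a given finite set of affine hyperplanes, then $u\theta+\rho$ avoids them for large $u$.
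This proves (2).
\qed

\subsection{Proof of Proposition \ref{p:dict}}

By \eqref{eq:param} and \eqref{eq:leg}, Proposition \ref{p:chain} applies to each leg.
If $\sigma$ comes from a tuple of members, the $j$-th leg reduces to $\pi_j\otimes\det^{-c_1(\psi_j)}$.
Otherwise some leg reduces to zero, or some $V_i$ does not exist.
The twists cancel against $\det^{-\lambda_0}$.
So (1) follows from \eqref{eq:stages} and its smooth analogue.

For (2), fix a leg with maps $x_t:V_t\to V_{t-1}$, and put $x_d=0$.
Define an operator on $V_t$ by
\[
A^{(t)}=c_{t+1}-x_{t+1}x_{t+1}^\dagger.
\]
The equation at $t\ge1$ reads $x_t^\dagger x_t=c_t-A^{(t)}$.
Assume by descending induction that $A^{(t)}$ is diagonalizable, with the eigenvalue $c_u$ on a subspace of signature $(p_u,q_u)$ for each $u>t$.
Then $c_t-A^{(t)}$ has positive eigenvalues.
The solutions are the maps
\[
x_t=\iota\circ(c_t-A^{(t)})^{1/2},
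\]
where $\iota$ is an isometric embedding.
For such a map, $A^{(t-1)}$ corresponds to $A^{(t)}$ on $\iota(V_t)$ and is $c_t$ on the orthogonal complement.

It follows that $A^{(0)}$ identifies the solutions on the $j$-th leg, modulo $\prod_{t\ge1}\U(V_t)$, with $\OO_{\pi_j}$.
The equation at the vertex $0$ says that the sum of the $k$ operators $A^{(0)}$ is zero.
\qed

\section{Computation of iterated theta lifts}
\label{s:chain}

It remains to prove Proposition \ref{p:chain}.
We first show that non-injective maps contribute nothing, and then compute on the injective ones.

\subsection{The Capelli identity}

Let $X=\Hom(V,W)$, where $\dim V=m\ge1$ and $\dim W=N$.
Let $Z\subset X$ be the locus of non-injective maps.
Let $\g_V$ act on $D_X$-modules through \eqref{eq:action}.

\begin{lem}
\label{l:capelli}
Let $E$ be the space of global sections of a $D_X$-module supported on $Z$.
Let $M$ be a $\g_V$-module with real infinitesimal character $(-a_1,\dots,-a_m)$, where $a_t>-\frac12(N-m+1)$ for all $t$.
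Then $H_*(\g_V;E\otimes M)=0$.
\end{lem}

\begin{proof}
For $u\ge0$, let $C_u$ be the element of the center of $U(\g_V)$ whose value at the infinitesimal character $(a_1,\dots,a_m)$ is
\[
\prod_{t=1}^m\Big(a_t+\frac{N-m+1}2+u\Big).
\]
Let $x_J$ and $\partial_J$ run over the $m\times m$ minors of the matrices $(x_{ia})$ and $(\partial/\partial x_{ia})$.
The Capelli identity \cite{hu} says that $\sum_Jx_J\partial_J$ is the image of the central element with values $\prod_t(a_t-\frac{N-m+1}2)$.
The sum is empty if $m>N$.
The Fourier transform negates the infinitesimal character, so it turns this identity into
\[
\sum_J\partial_Jx_J=C_0.
\]
Since $x_J$ is a semi-invariant of weight $\det$, we have $C_ux_J=x_JC_{u+1}$.
Hence
\[
\sum_{J_1,\dots,J_u}\partial_{J_1}\cdots\partial_{J_u}x_{J_u}\cdots x_{J_1}=C_0C_1\cdots C_{u-1}.
\]
Every element of $E$ is killed by a power of the ideal generated by the $x_J$.
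So $E$ is the union of the $\g_V$-submodules $E_u=\ker(C_0\cdots C_{u-1})$.

The center acts on $H_*(\g_V;E_u\otimes M)$ through $E_u$.
It also acts through $M$, by the character $(a_1,\dots,a_m)$.
The element $C_0\cdots C_{u-1}$ acts by zero in the first way and by a positive scalar in the second.
So this homology vanishes, and the lemma follows by passing to the limit.
\end{proof}

\subsection{The injective locus}

We return to the notation of Proposition \ref{p:chain}.
Put
\[
X=\prod_tX_t,\quad X_t=\Hom(V_t,V_{t-1}),\qquad
G=\prod_t\GL(V_t),\qquad K=\prod_t\GL(V_{t,+})\times\GL(V_{t,-}),
\]
where $1\le t<d$.
Let $L=\prod_tL_t\subset X$, with $L_t$ as in \S\ref{ss:weil}.
Let $X^\circ=\prod_tX_t^\circ$ be the open set of tuples of injective maps.

Replace each factor $\Gamma(X_t,\delta_{L_t})$ of $\Omega$ by the \v Cech complex of $\delta_{L_t}$ on $X_t^\circ$, taken for the cover defined by the maximal minors.
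This gives a bounded complex $\Omega^\circ$ of $\g\oplus\g_W$-modules and a map $\Omega\to\Omega^\circ$.
As $\k$ need not act locally finitely on $\Omega^\circ$, we work for now with absolute Lie algebra homology.

\begin{lem}
\label{l:open}
We have $H_h(\g;\Omega^\circ)\cong\pi\otimes H_h(\k;\C)$ as $\g_W$-modules.
\end{lem}

\begin{proof}
If some $V_t$ does not embed in $V_{t-1}$, then $L\cap X^\circ$ is empty and both sides vanish.
So assume that all the embeddings exist.
Taking images gives a principal $G$-bundle $f:X^\circ\to\Fl$.
It restricts to a principal $K$-bundle $L\cap X^\circ\to Y$.

By \eqref{eq:action}, the action of $\g$ defining $\Omega$ is the action by vector fields, twisted by the algebraic character
\[
\chi=\prod_t{\det}_{V_t}^{-b_t},\qquad b_t=\lambda_t-\tfrac12(\alpha_{t-1}-\alpha_{t+1})\in\Z.
\]
The action of $\g_W$ is twisted by $\det_W^{-\alpha_1/2}$.
The $G$-invariants in $f_*\OO_{X^\circ}\otimes\chi$ form the line bundle $\LL=\bigotimes_t(\det\UU_t)^{-b_t}$.
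Since $c_1=0$ and
\[
\nu_{t+1}-\nu_t=-\lambda_t+\tfrac12(m_t+m_{t+1})=-b_t,
\]
we have $\LL\otimes\det_W^{-\alpha_1/2}=\LL_\nu$.

The map $f$ is affine.
So $H_*(\g;\Omega^\circ)$ is the hypercohomology on $\Fl$ of the Chevalley--Eilenberg complex of $f_*(\delta_L|_{X^\circ})\otimes\chi$.
The homology sheaves $\mathcal H_h$ of this complex are modules over the sheaf of differential operators on $\LL$, through which $\g_W$ acts.

Locally on $\Fl$, we can trivialize $f$ so that $L\cap X^\circ=Y\times K$.
Then $\delta_L=\delta_Y\boxtimes\delta_K$, and
\[
\Gamma(G,\delta_K)\cong U(\g)\otimes_{U(\k)}\big(\C[K]\otimes\det(\g/\k)\big).
\]
Shapiro's lemma and the Peter--Weyl theorem give
\[
H_h(\g;\Gamma(G,\delta_K)\otimes\chi)\cong H_h(\k;\C[K])\cong H_h(\k;\C).
\]
So $\mathcal H_h\otimes\LL^{-1}$ is locally isomorphic to $\delta_Y\otimes H_h(\k;\C)$.
By Kashiwara's equivalence, it is the direct image of a vector bundle with a flat connection on $Y$.
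This connection is trivial, as $Y$ is projective and simply connected.
Hence
\[
\mathcal H_h\cong\delta_Y\otimes\LL\otimes H_h(\k;\C).
\]
By \eqref{eq:loc}, these sheaves have no higher cohomology, and the lemma follows.
\end{proof}

\begin{lem}
\label{l:remove}
The map $H_*(\g;\Omega)\to H_*(\g;\Omega^\circ)$ is an isomorphism.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial.
We may assume that $V_1\ne0$, since otherwise the first factor of $\Omega$ is trivial and the induction hypothesis applies directly.

Take homology first with respect to the $\g_{V_t}$ with $t\ge2$.
We apply the induction hypothesis and Lemma \ref{l:open} to the chain $V_1,\dots,V_{d-1}$.
They show that the factors with $t\ge2$ of $\Omega$ and of $\Omega^\circ$, twisted by $\det_{V_1}^{-\lambda_1}$, give quasi-isomorphic bounded complexes of $\g_{V_1}$-modules.
The homology modules of these complexes are sums of copies of a single module $M$.

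If $M\ne0$, then the negative of its infinitesimal character is the union of the segments of length $m_u$ and center $\lambda_1+\dots+\lambda_{u-1}$, for $2\le u\le d$.
Each entry $a$ of the $u$-th segment satisfies
\[
a\ \ge\ \lambda_1+\dots+\lambda_{u-1}-\frac{m_u-1}2\ \ge\ \frac{m_u-m_1}2-\frac{m_u-1}2\ >\ -\frac{m_1+1}2.
\]
Since $m_1=\dim W-\dim V_1$, the module $M$ satisfies the hypothesis of Lemma \ref{l:capelli}.

Now consider the cone of the map from $\Gamma(X_1,\delta_{L_1})$ to its \v Cech complex.
Its cohomology groups are the local cohomology modules of $\delta_{L_1}$ along $X_1\smallsetminus X_1^\circ$.
These are $D$-modules supported on the non-injective locus.
By Lemma \ref{l:capelli}, their tensor products with $M$ have no $\g_{V_1}$-homology.
This proves the lemma.
\end{proof}

\subsection{Completion of the proof}

Lemmas \ref{l:open} and \ref{l:remove} give $H_h(\g;\Omega)\cong\pi\otimes H_h(\k;\C)$.
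In particular,
\[
H_0(\g,\k;\Omega)=H_0(\g;\Omega)\cong\pi,
\]
and $H_h(\g;\Omega)=0$ for $h>\dim\k$.
Since $\k$ acts semisimply on $\Omega$, we have the Hochschild--Serre spectral sequence
\[
E^2_{h,h'}=H_h(\g,\k;\Omega)\otimes H_{h'}(\k;\C)\ \Longrightarrow\ H_{h+h'}(\g;\Omega).
\]
If $h$ is maximal with $H_h(\g,\k;\Omega)\ne0$, then the nonzero term $E^2_{h,\dim\k}$ survives.
This forces $h=0$.

Finally, $(\Omega^\infty)_\g$ is a smooth Fr\'echet representation of $\tU(W)$ of moderate growth.
The image of $\Omega$ in it is dense and is a quotient of $\pi$.
This image is admissible, so it is the whole space of $\k_W$-finite vectors.
Since $\pi$ is irreducible or zero, the Casselman--Wallach theorem \cite{wallach} shows that $(\Omega^\infty)_\g$ is $\pi^\infty$ or zero.

It remains to see that $(\Omega^\infty)_\g\ne0$ when $\pi\ne0$, and we argue by induction on $d$.
The factors with $t\ge2$, twisted by $\det_{V_1}^{-\lambda_1}$, reduce to a module $M$.
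We have
\[
\pi\cong H_0(\g_{V_1},\k_{V_1};\omega(V_1,W)\otimes M),
\]
so $M$ is irreducible and $M^\vee\boxtimes\pi$ is a quotient of $\omega(V_1,W)$.
The theorem of Bao--Sun then gives a nonzero continuous $\g_{V_1}$-invariant bilinear map
\[
\omega^\infty(V_1,W)\times M^\infty\longrightarrow\pi^\infty.
\]
By the induction hypothesis, $M^\infty$ is the space of coinvariants of the remaining factors of $\Omega^\infty$.
We thus obtain a nonzero continuous $\g$-invariant map on $\Omega^\infty$.
This proves Proposition \ref{p:chain}, and with it all the results of \S\ref{s:main}.
\qed

\end{document}
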